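# Full concentration of eigenfunctions on KAM tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gomes and Hassell proved that in a one-parameter family of KAM Hamiltonians on a surface, for almost every parameter, almost every KAM torus carries positive mass of a semiclassical measure. We prove that for generic families, in every dimension and for *every* parameter, *every* KAM torus carries the *full* mass of a semiclassical measure. Moreover, almost all KAM quasimodes are within $O(h^\infty)$ of true eigenfunctions. For Laplacians of generic metrics, and Schrödinger operators with generic potentials, we prove the optimal analogue allowed by time reversal. We also strengthen the Gomes–Hassell theorem under its original hypotheses.

## 1. Introduction

### 1.1. Previous results

KAM tori carry very accurate quasimodes (Colin de Verdière [CdV], Lazutkin [La], Popov [Po]). Quasimodes need not be close to eigenfunctions (Arnold [Ar]). Percival [Pe] conjectured that the tori nevertheless account for a "regular" part of the spectrum. Zelditch asked whether true eigenfunctions concentrate on individual tori (see [GH]).

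Gomes [Go2] showed that generic KAM Hamiltonians are not quantum ergodic. Gomes and Hassell [GH] considered Gevrey families $H(\theta,I;t)$ on surfaces, with $H(\theta,I;0)=H^0(I)$ nondegenerate. They assumed that $H^0$ and the $\theta$-average $\bar q$ of $\partial_tH|_{t=0}$ have independent gradients. They proved that for almost every small $t$ and almost every KAM torus, some semiclassical measure has positive mass on the torus. Yuan and Li [YL] give the same conclusion in higher dimensions, for Bruno–Rüssmann frequencies, under an independence condition on higher $t$-derivatives. These results neither identify the measure nor bound the mass below uniformly over the tori.

In other settings, Gomes [Go1] proved a form of Percival's conjecture for mushroom billiards. Li and Zworski [LZ] obtained eigenfunctions concentrating on the bouncing-ball set of almost every stretched stadium.

### 1.2. Setting

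Let $M$ be a closed connected smooth manifold of dimension $n\ge2$. Operators act on half-densities. Fix a quantization $\mathrm{Op}_h(a)=\sum_\nu\chi_\nu\, a^w(x,hD)\,\chi_\nu$, using Weyl quantization in charts and real cutoffs with $\sum\chi_\nu^2=1$. Unit vectors $u_h$ *have semiclassical measure* $\nu$ if
$$\langle \mathrm{Op}_h(a)u_h,u_h\rangle\to\int a\,d\nu$$
for all $a$ in the Schwartz space $\mathcal S(T^*M)$.

Call $P_h$ *admissible* if it is a formally self-adjoint semiclassical pseudodifferential operator of order $\varrho>0$ with full symbol $p+O_{S^\varrho}(h)$, where $p$ is independent of $h$ and $p\ge c|\xi|^\varrho-C$.

A *Diophantine torus* of $p$ is a smooth embedded invariant Lagrangian torus $\Lambda$ with coordinates $\theta\in\mathbb T^n$ in which $H_p=\omega\cdot\partial_\theta$, with $\omega$ Diophantine. It has a unique invariant probability measure $\delta_\Lambda$. Distinct Diophantine tori are disjoint.

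A *KAM torus* is a Diophantine torus every neighbourhood of which contains infinitely many Diophantine tori. By the KAM theorem [Pö], this includes all Diophantine tori with nondegenerate torsion, in particular those of [GH].

Let $T\subset\mathbb R^d$ be open, and let $h$ range over a set $\mathcal H\subset(0,1]$ accumulating at $0$. Let $P_h(t)$ be admissible, locally uniformly in $t\in T$. Assume that on each compact subset of $T$, for some $C$,
$$\|P_h(t)-P_{h'}(t')\|_{H^\varrho\to L^2}\le C\min(h,h')^{-C}\big(|t-t'|+|h-h'|\big).\tag{1}$$
For symbols smooth in $(t,h)$ up to $h=0$, this holds with $\mathcal H=(0,1]$. For symbols Lipschitz in $t$, with no regularity in $h$, it holds with $\mathcal H=\{1/j:j\in\mathbb N\}$.

Fix real $b_1,b_2,\dots\in\mathcal S(T^*M)$, summable in every seminorm, such that no nonzero compactly supported distribution annihilates all of them. They can be taken arbitrarily small, and Gevrey if $M$ is. Put
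$$b_s=\sum_j s_jb_j,\qquad s_j\text{ independent and uniform in }[-1,1].$$
Finally fix an integer $k\ge0$ and a nowhere vanishing real $\varphi\in C^1(T)$, and set
$$A_h(t)=P_h(t)+\varphi(t)\,h^k\,\mathrm{Op}_h(b_s).\tag{2}$$

### 1.3. New results

**Theorem 1.** *For almost every $s$ the following holds. For every $t\in T$ and every KAM torus $\Lambda$ of the principal symbol of $A_h(t)$, there are normalized eigenfunctions $u_h$ of $A_h(t)$, one for each small $h\in\mathcal H$, with semiclassical measure $\delta_\Lambda$.*

Two special cases are worth stating.

* Take $k=0$, $T=\mathbb R\setminus\{0\}$ and $\varphi(t)=t$. For any $P_h$ and almost every direction $b$, the conclusion holds for $P_h+t\,\mathrm{Op}_h(b)$ at all $t\ne0$.
* Take $\varphi=1$ and $k\ge2$ as large as desired. The principal and subprincipal symbols are then unchanged. Thus every family of classical Hamiltonians is covered, with no transversality or genericity assumption on the dynamics.

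A *KAM quasimode system* is a family $v_m$, $m\in\mathcal M_h$, of quasimodes of the type constructed by Popov. It is attached to a compact union $X$ of tori, and $\#\mathcal M_h\sim(2\pi h)^{-n}\mathrm{vol}\,X$. The precise definition is in §4.3.

**Theorem 2.** *For almost every $s$, every $t\in T$, and every KAM quasimode system of $A_h(t)$, there are sets $\mathcal M_h'\subset\mathcal M_h$ with $\#\mathcal M'_h/\#\mathcal M_h\to1$ and eigenfunctions $u_m$, $m\in\mathcal M_h'$, with distinct simple eigenvalues, such that*
$$\max_{m\in\mathcal M_h'}\|u_m-v_m\|=O(h^\infty).$$

This is a strong form of the regular half of Percival's conjecture for these operators.

The next theorem uses only geometric perturbations. Let $-\Lambda$ be the image of $\Lambda$ under $\xi\mapsto-\xi$, and put $\delta^{\rm sym}_\Lambda=\frac12(\delta_\Lambda+\delta_{-\Lambda})$.

**Theorem 3.**

*(a) Fix a metric $g$. For a residual set of $V\in C^\infty(M;\mathbb R)$ and every Diophantine torus $\Lambda$ of $|\xi|_g^2+V$, the measure $\delta_\Lambda^{\rm sym}$ is the semiclassical measure of a sequence of eigenfunctions of $-h^2\Delta_g+V$.*

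*(b) For a residual set of smooth metrics $g$ and every Diophantine torus $\Lambda\subset S_g^*M$ of the geodesic flow, $\delta^{\rm sym}_\Lambda$ is the semiclassical measure of a sequence of Laplace eigenfunctions. The same holds for a residual subset of each conformal class.*

The set of semiclassical measures is closed. So in (b), any closed geodesic whose lift is a Hausdorff limit of Diophantine tori carries the full mass of a sequence of eigenfunctions. Elliptic closed geodesics of twist type on surfaces are examples.

Genericity cannot be dropped from Theorem 1, and the symmetrization in Theorem 3 is necessary. A generic metric near a flat one has KAM tori $\Lambda\ne-\Lambda$ and simple spectrum [Uh]. Its eigenfunctions are real up to a phase, so no semiclassical measure gives $\Lambda$ mass above $1/2$.

The last theorem needs no additional perturbation. As in [GH], take the action domain $\mathcal D$ such that $(H^0,\bar q)$ is bi-Lipschitz on it. Locally this is automatic. Let $\mathcal E(t)\subset\mathcal D$ be the compact set of actions of the KAM tori $\Lambda_I$, and let $[E_-,E_+]$ contain their energies.

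**Theorem 4.** *Under the hypotheses of [GH, Theorem 1.1] there are $t_0>0$ and a set $Z$ of Hausdorff dimension zero with the following property. For $t\in(0,t_0)\setminus Z$ there is a measurable $\mathcal N:\mathcal E(t)\to\{1,2,\dots,\infty\}$ with*
$$(2\pi)^2\int_{\mathcal E(t)}\mathcal N\,dI\le\mathrm{vol}\{E_-\le p_t\le E_+\},$$
*such that each $\Lambda_I$ has mass at least $1/\mathcal N(I)$ for some semiclassical measure of eigenfunctions.*

Here $p_t$ is the principal symbol. Since $\mathcal N<\infty$ almost everywhere, this contains the theorem of [GH]. If the tori fill a fraction $1-\varepsilon$ of the energy shell, then all but a fraction $\varepsilon/(1-\varepsilon)$ of them have $\mathcal N=1$, hence full mass.

### 1.4. Method

Varying a parameter to control eigenfunctions is Hassell's idea [Ha]. Asch and Knauf [AK] earlier compared quantum group velocities with classical velocities on KAM tori.

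In [GH] one bounds the number of eigenvalues near a quasi-eigenvalue. For Theorems 1 and 2 we instead show that $r$ independent near-crossings of eigenvalues behave like a condition of codimension $r$. Taking $r$ larger than the number of parameters removes all exceptional parameters. For Theorem 3 we add a tiny potential concentrated near the nodal set of a quasimode, which forces an eigenfunction to be locally almost proportional to that quasimode.

## 2. Preliminaries

We use the following standard facts about admissible operators for small $h$ [Zw].

* $P_h$ is self-adjoint on $H^\varrho$, is bounded below, and has discrete spectrum. Also $\|u\|_{H^\varrho}\le Ch^{-\varrho}(\|P_hu\|+\|u\|)$.
* The number of eigenvalues in a closed interval $J$ that is bounded above is at most $(2\pi h)^{-n}(\mathrm{vol}\,p^{-1}(J)+o(1))$.
* If $\|u_h\|=1$, $(P_h-E_h)u_h=o(h)$ and $E_h\to E$, then a subsequence has a semiclassical measure. It is an invariant probability measure on $\{p=E\}$.

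Eigenvalues are counted with multiplicity. If $\Pi$ is the spectral projector of a self-adjoint $A$ onto $[E-\rho,E+\rho]$, then
$$\|v-\Pi v\|\le\rho^{-1}\|(A-E)v\|.\tag{3}$$

A *quasimode* $(v_h,E_h)$ consists of unit vectors and bounded real numbers with $\|(P_h-E_h)v_h\|=O(h^\infty)$, possibly along a sequence of $h$. The next lemma is classical (cf. [CdV]). We include the proof because we need it for all small $h$ and with $h$-dependent lower-order terms.

**Lemma 5.** *Let $P_h$ be admissible and let $\Lambda\subset\{p=E\}$ be a Diophantine torus. There is a quasimode $(v_h,E_h)$, defined for all small $h$, with $E_h=E+O(h)$ and semiclassical measure $\delta_\Lambda$. Moreover $v_h$ is a Lagrangian state on $\Lambda$.*

*Proof.* Let $\mathcal I$ be the space of Lagrangian states on $\Lambda$, with amplitudes bounded in $C^\infty$ uniformly in $h$, scaled to be bounded in $L^2$. We recall their symbol calculus [Du].

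The symbol $\sigma(v)$ of $v\in\mathcal I$ is defined modulo $O(h)$. It is a half-density on $\Lambda$ with values in a flat Hermitian line bundle, whose holonomy is given by the action integrals and the Maslov class. Every bounded family of smooth sections is a symbol, and states with symbol $O(h)$ lie in $h\mathcal I$. We have $\langle\mathrm{Op}_h(a)v,v\rangle=\int_\Lambda a|\sigma(v)|^2+O(h)$. Finally, $h^{-1}(P_h-E)v$ lies in $\mathcal I$ and has symbol $(-i\mathcal L_{H_p}+p_1)\sigma(v)$, where $p_1$ is the real subprincipal symbol.

Trivialize the bundle by a unit section with connection form $i\alpha\cdot d\theta$, where $\alpha=\alpha(h)\in[0,1)^n$, and use the half-density $|d\theta|^{1/2}$. The transport operator becomes $-i\omega\cdot\partial_\theta+\omega\cdot\alpha+p_1$.

Since $\omega$ is Diophantine, $\omega\cdot\partial_\theta$ has a continuous inverse on smooth functions of mean zero. Solve $\omega\cdot\partial_\theta\psi=\bar p_1-p_1$, where $\bar p_1$ is the mean, and multiply the trivializing section by $e^{i\psi}$. The transport operator is now $-i\omega\cdot\partial_\theta+E_1$, with $E_1=\omega\cdot\alpha+\bar p_1$.

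Take $v_0\in\mathcal I$ with symbol $1$. Suppose that, for some $j\ge1$,
$$(P_h-E-hE_1-\dots-h^jE_j)(v_0+\dots+h^{j-1}v_{j-1})=h^{j+1}f,\qquad f\in\mathcal I.$$
This holds for $j=1$. Let $E_{j+1}$ be the mean of $\sigma(f)$, and choose $v_j$ with $-i\omega\cdot\partial_\theta\sigma(v_j)=E_{j+1}-\sigma(f)$. Then the statement holds for $j+1$.

Sum asymptotically and normalize. By self-adjointness the quasi-eigenvalue may be replaced by its real part. The symbol has constant modulus, so the measure is $\delta_\Lambda$. ∎

## 3. Simultaneous crossings are rare

**Lemma 6.** *Let $A$ be self-adjoint and bounded below, with compact resolvent. Let $B_1,\dots,B_r$ be self-adjoint with $\|B_l\|\le1$, and put $A(x)=A+\sum x_lB_l$. Let $D\in\mathbb N$, $0<\gamma\le1$ and $0<\delta\le\gamma/(16r)$. Let $Z$ be the set of $x\in\mathbb R^r$ for which there are reals $E_i$ and unit vectors $v_i,w_i$, $1\le i\le r$, such that:*

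1. *$\|(A(x)-E_i)v_i\|\le\delta$ and $\|(A(x)-E_i)w_i\|\le\delta$;*
2. *$A(x)$ has at most $D$ eigenvalues in $(-\infty,E_i+1]$;*
3. *the matrix $G_{il}=\langle B_lv_i,v_i\rangle-\langle B_lw_i,w_i\rangle$ satisfies $|Gy|\ge\gamma|y|$ for all $y\in\mathbb R^r$.*

*Then $Z$ has outer measure at most $C_r(D^2\delta\gamma^{-3})^r$.*

The proof is a quantitative version of a classical fact: a convex function has an $r$-dimensional subdifferential only on a set of codimension at least $r$ (see [AAC]).

*Proof.* Put $\rho=16r\delta/\gamma\le1$ and let $x\in Z$. Replace $v_i,w_i$ by their normalized spectral projections onto $[E_i-\rho,E_i+\rho]$. By (3), each vector moves by at most $\gamma/(8r)$, so each entry of $G$ changes by at most $\gamma/(2r)$. The new matrix satisfies $|Gy|\ge\gamma|y|/2$.

Let $S_j(x)$ be the sum of the lowest $j$ eigenvalues of $A(x)$, and let $S=S_1+\dots+S_D$. Ky Fan's principle says that for orthonormal $f_1,\dots,f_j$ in the domain and any $x'$,
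$$S_j(x')\le\sum_{q\le j}\langle A(x)f_q,f_q\rangle+\sum_l(x'_l-x_l)\sum_{q\le j}\langle B_lf_q,f_q\rangle.\tag{4}$$
Consider the convex set
$$\Gamma(x)=\{\zeta\in[-D^2,D^2]^r:\ S(x')\le S(x)+\zeta\cdot(x'-x)+2\rho\ \text{ for all }x'\}.$$

Let $u_1,u_2,\dots$ be an ordered orthonormal eigenbasis of $A(x)$. Fix $i$, and let $j_i\le D$ be the first index whose eigenvalue lies in $[E_i-\rho,E_i+\rho]$. Then $v_i$ is orthogonal to $u_1,\dots,u_{j_i-1}$, and $\langle A(x)v_i,v_i\rangle$ exceeds that eigenvalue by at most $2\rho$.

Apply (4) to $u_1,\dots,u_j$ when $j\ne j_i$, and to $u_1,\dots,u_{j-1},v_i$ when $j=j_i$. Summing over $j\le D$ gives an element $\zeta_i^+\in\Gamma(x)$. Using $w_i$ instead gives $\zeta_i^-\in\Gamma(x)$. The difference $\zeta_i^+-\zeta_i^-$ is the $i$-th row $G_i$ of $G$.

Let $\zeta(x)$ be the average of these $2r$ points. By convexity, $\zeta(x)+\frac1{2r}\sum_i\pm G_i\in\Gamma(x)$ for every choice of signs. Choosing the signs according to $x'$ gives
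$$S(x')\le S(x)+\zeta(x)\cdot(x'-x)-\frac{\gamma}{4r}|x'-x|+2\rho.$$
If also $x'\in Z$, add the inequality with $x$ and $x'$ exchanged:
$$\frac\gamma{2r}|x'-x|\le|\zeta(x)-\zeta(x')|\,|x'-x|+4\rho.$$
Thus $|\zeta(x)-\zeta(x')|\le\gamma/(4r)$ implies $|x-x'|\le16r\rho/\gamma=256r^2\delta/\gamma^2$.

Partition $[-D^2,D^2]^r$ into $O_r((D^2/\gamma)^r)$ sets of diameter at most $\gamma/(4r)$. Their preimages under $\zeta$ cover $Z$ and have diameter $O_r(\delta/\gamma^2)$. ∎

## 4. Proofs of Theorems 1 and 2

Throughout this section $r=d+2$.

### 4.1. Excluding $r$ independent crossings

**Proposition 7.** *For almost every $s$ the following holds for every $t\in T$. Suppose that, along a sequence $h\to0$ in $\mathcal H$, we have quasimodes $(v_i,E_i)$ and $(w_i,E_i)$ of $A_h(t)$ and numbers $\sigma_i\ge h$, for $1\le i\le r$. Suppose that*
$$\sigma_i^{-1}\big(\langle\mathrm{Op}_h(a)v_i,v_i\rangle-\langle\mathrm{Op}_h(a)w_i,w_i\rangle\big)\to L_i(a)\qquad(a\in\mathcal S),$$
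*where the $L_i$ are compactly supported distributions. Then $L_1,\dots,L_r$ are linearly dependent.*

*Proof.* Fix a member $T'$ of a compact exhaustion of $T$, an integer $R$, and distinct indices $j_1,\dots,j_r$. There are countably many such choices. Put $B_l=\mathrm{Op}_h(b_{j_l})$.

Call $(t,h,s)$ *$(\delta,\gamma)$-degenerate* if there are $E_i\in[-R,R]$ and unit vectors $v_i,w_i$ with
$$\|(A_h(t)-E_i)v_i\|<\delta,\qquad\|(A_h(t)-E_i)w_i\|<\delta,$$
whose matrix $G$, defined as in Lemma 6, has least singular value at least $\gamma$. For fixed $(t,h)$ this is an open condition on $s$.

Fix $t\in T'$ and a small $h$, and condition on all coordinates of $s$ except $s_{j_1},\dots,s_{j_r}$. Let $C_0\ge1$ bound the norms $\|B_l\|$. Apply Lemma 6 to the operators $B_l/C_0$, with $x_l=C_0\varphi(t)h^ks_{j_l}$ and $D=O(h^{-n})$. For $\gamma\le1$ and $\delta/\gamma$ small this gives
$$\mathbb P\big((t,h,s)\text{ is }(\delta,\gamma)\text{-degenerate}\big)\le C(h^{-2n-k}\delta\gamma^{-3})^r.\tag{5}$$

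Now let $\varepsilon=2^{-\ell}$, $\delta=\varepsilon^N$ and $\gamma=\varepsilon^2$, with $N>2$ to be chosen. Put $\Theta_\ell=T'\times(\mathcal H\cap[\varepsilon/2,\varepsilon])$. Choose a $\delta\varepsilon^{C_1}$-net in $\Theta_\ell$ with $O((\delta\varepsilon^{C_1})^{-d-1})$ points.

The vectors in the definition of degeneracy are $O(h^{-\varrho})$ in $H^\varrho$. Also, $h\partial_h\mathrm{Op}_h(b)$ is bounded in norm by a Schwartz seminorm of $b$. By (1), we can therefore fix $C_1$, independent of $N$ and $s$, so that for large $\ell$, moving $(t,h)$ to the nearest net point changes the residuals and $G$ by at most $\delta$. Hence, if some point of $\Theta_\ell$ is $(\delta,\gamma)$-degenerate, some net point is $(2\delta,\gamma/2)$-degenerate.

By (5), this event has probability at most
$$C(\delta\varepsilon^{C_1})^{-d-1}(\varepsilon^{-2n-k-6}\delta)^{d+2}=C\varepsilon^{N-C_2},$$
with $C_2$ independent of $N$. Take $N>C_2$. By Borel–Cantelli, almost surely $\Theta_\ell$ has no $(\delta,\gamma)$-degenerate point for large $\ell$. Fix $s$ for which this holds for all choices of $T'$, $R$ and $j_1,\dots,j_r$.

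Suppose the $L_i$ were independent. By the assumption on the $b_j$, the matrix $(L_i(b_j))_{i,j}$ has rank $r$, so some minor $L=(L_i(b_{j_l}))$ is invertible. For these indices $G=\mathrm{diag}(\sigma_i)(L+o(1))$, which has least singular value at least $ch$. The residuals are $O(h^\infty)$. So $\Theta_\ell$ has a degenerate point for infinitely many $\ell$, a contradiction. ∎

For the rest of this section fix such an $s$ and any $t$. Write $A_h=A_h(t)$, and let $p$ be its principal symbol.

### 4.2. Proof of Theorem 1

Let $\Lambda\subset\{p=E\}$ be a KAM torus. Choose $\chi\in C_c^\infty(\{|p-E|<1/2\})$ with $0\le\chi\le1$ and $\{\chi=1\}=\Lambda$. Among normalized eigenfunctions with eigenvalue in $[E-1,E+1]$, let $u_h$ maximize $\langle\mathrm{Op}_h(\chi)u,u\rangle$. We claim that the maximum tends to $1$.

Otherwise it is at most $1-2\varepsilon$ along a sequence, for some $0<\varepsilon<1/2$. Choose distinct Diophantine tori $\Lambda_1,\dots,\Lambda_r\subset\{\chi>1-\varepsilon\}$, with quasimodes $(v_i,E_i)$ from Lemma 5. By (3) there are normalized eigenfunctions $w_i$ with eigenvalues $E_i+O(h^\infty)$. Pass to a subsequence along which each $w_i$ has a semiclassical measure $\nu_i$.

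Proposition 7, with $\sigma_i=1$, gives a nontrivial relation $\sum c_i(\delta_{\Lambda_i}-\nu_i)=0$. Evaluating on $\Lambda_j$ gives $c_j=\sum_ic_i\nu_i(\Lambda_j)$. Hence
$$\sum_j|c_j|\le\sum_i|c_i|\,\nu_i(\Lambda_1\cup\dots\cup\Lambda_r).$$
So some $\nu_i$ gives this union mass $1$. Then $\int\chi\,d\nu_i>1-\varepsilon$, a contradiction.

Every subsequential semiclassical measure of $u_h$ is therefore an invariant probability measure with $\int\chi\,d\nu=1$. It is supported on $\Lambda$, so it equals $\delta_\Lambda$. ∎

### 4.3. Proof of Theorem 2

Let $\Phi:\mathbb T^n\times\mathcal D\to T^*M$ be a symplectic embedding, with $\mathcal D\subset\mathbb R^n$ open. Let $\mathcal E\subset\mathcal D$ be compact and of positive measure. Assume that for $I\in\mathcal E$ the torus $\Lambda_I=\Phi(\mathbb T^n\times\{I\})$ is Diophantine, with flow linear in $\theta$. Put
$$X=\bigcup_{I\in\mathcal E}\Lambda_I,\qquad\bar a(I)=(2\pi)^{-n}\int a(\Phi(\theta,I))\,d\theta.$$
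Let $\{I_m\}_{m\in\mathbb Z^n}$ be a translate of $h\mathbb Z^n$, and let $\mathcal M_h=\{m:\mathrm{dist}(I_m,\mathcal E)<\sqrt n\,h\}$.

A *KAM quasimode system* consists of these data, unit vectors $v_m$ and reals $\mu_m$, such that uniformly in $m\in\mathcal M_h$:

* **(Q1)** $\|(A_h-\mu_m)v_m\|=O(h^\infty)$ and $\mu_m=\bar p(I_m)+o(1)$.
* **(Q2)** For $a\in\mathcal S$, we have $\langle\mathrm{Op}_h(a)v_m,v_m\rangle=\bar a(I_m)+ha_1(I_m;h)+O(h^2)$, with $a_1(\cdot;h)$ uniformly bounded and uniformly Lipschitz.

Popov's theorem ([Po]; see [GH, §2]) provides such systems for Gevrey operators with vanishing subprincipal symbol whose principal symbol is a small perturbation of a nondegenerate integrable one. There $v_m=U_he_m$, where $U_h$ quantizes $\Phi$ and the $e_m$ are exponentials. Property (Q2) follows from Egorov's theorem, because the diagonal entry of $U_h^*\mathrm{Op}_h(a)U_h$ at $e_m$ is the $\theta$-average of its full symbol at $I_m$.

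We now prove the theorem. Since $\mathcal E$ is compact, the measures $h^n\sum_{m\in\mathcal M_h}\delta_{I_m}$ converge to Lebesgue measure on $\mathcal E$. The pushforward of the limit by $\bar p$ has no atoms, because $dp\ne0$ on $X$.

Let $\rho_h=O(h^\infty)$ be a positive bound for the residuals in (Q1). Put $\mathcal W_m=[\mu_m-\sqrt{\rho_h},\mu_m+\sqrt{\rho_h}]$. Each window contains an eigenvalue. Let $\mathcal M_h'$ consist of those $m$ whose window meets no other window and contains exactly one eigenvalue. By (3), it suffices to show that $\#\mathcal M'_h/\#\mathcal M_h\to1$.

Fix a small $\varepsilon>0$. Choose a real $\chi\in C_c^\infty(T^*M)$, equal to $1$ on $X$, with $\int\chi^2\le(1+\varepsilon)\mathrm{vol}\,X$. Call $m$ *bad* if either

* (a) $\mathcal W_m$ contains the eigenvalue of a normalized eigenfunction $w$ with $\|\mathrm{Op}_h(\chi)w\|^2\le1-\varepsilon$, or
* (b) $\mathcal W_m$ meets $\mathcal W_{m'}$ for some $m'\ne m$.

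We claim that there are $o(h^{-n})$ bad indices. Suppose not. By the absence of atoms, along a sequence of $h$ we can choose $r$ bad indices whose actions converge to points of $\mathcal E$ with *distinct energies*.

Consider one of these indices, with $I_m\to I$. Passing to subsequences, we choose a partner $w$ for $v_m$ and a number $\sigma$, and compute the limit $L$ of Proposition 7.

In case (a), take the given $w$ and $\sigma=1$. Then $L=\delta_{\Lambda_I}-\nu$, where $\nu$ is the measure of $w$ and $\int\chi^2d\nu\le1-\varepsilon$.

In case (b), take $w=v_{m'}$ and $\sigma=|I_m-I_{m'}|\ge h$. Let $I_{m'}\to I'$, so that $\bar p(I')=\bar p(I)$. If $I'\ne I$, then $L=(\delta_{\Lambda_I}-\delta_{\Lambda_{I'}})/|I-I'|$. If $I'=I$, then (Q2) gives $L(a)=y\cdot\nabla\bar a(I)$, where $y=\lim(I_m-I_{m'})/\sigma$ is a unit vector.

In every case $L$ is nonzero and supported in $\{p=\bar p(I)\}$. The $r$ distributions have disjoint supports, so they are independent. This contradicts Proposition 7 and proves the claim.

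The remaining windows are disjoint. The total number of eigenvalues in them is at most
$$\frac{\|\mathrm{Op}_h(\chi)\|_{\rm HS}^2}{1-\varepsilon}\le\Big(\frac{1+\varepsilon}{1-\varepsilon}+o(1)\Big)\#\mathcal M_h.$$
There are $(1-o(1))\#\mathcal M_h$ such windows, each containing an eigenvalue. So at most $(2\varepsilon/(1-\varepsilon)+o(1))\#\mathcal M_h$ of them contain more than one. Let $\varepsilon\to0$. ∎

## 5. Laplacians and Schrödinger operators

We identify functions with half-densities using the Riemannian volume. The main step is a closing lemma for quasimodes.

**Proposition 8.** *Let $P_h=-h^2\Delta_g+V$, let $\Lambda\subset\{p=E\}$ be a Diophantine torus, and let $N\in\mathbb N$. For small $h$ there are real $W_h\in C^\infty(M)$ with $\|W_h\|_{C^N}=O(h^N)$, and eigenvalues $\lambda_h\to E$ of $P_h+W_h$, such that every choice of real normalized eigenfunctions for $\lambda_h$ has semiclassical measure $\delta_\Lambda^{\rm sym}$.*

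*Proof.* **Step 0: a ball without caustics.** The projection $\pi:\Lambda\to M$ has rank $n$ somewhere. Otherwise, on an open set where its rank is maximal, there is a smooth nonzero vertical field $Y=y\cdot\partial_\xi$ tangent to $\Lambda$. The field $[H_p,Y]$ is also tangent to $\Lambda$, and its $x$-component is $-(\partial_\xi^2p)y$. The symplectic product of the two fields is $\pm y\cdot(\partial_\xi^2p)y\ne0$. This is impossible on a Lagrangian.

By Sard's theorem, $\pi(\Lambda)$ therefore contains a regular value. Over a small coordinate ball $B$ around it, $\Lambda\cup-\Lambda$ is a disjoint union of graphs of $dS_1,\dots,dS_q$. Fix a nonzero $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$. Then $\int\chi\,d\delta^{\rm sym}_\Lambda>0$. We may assume $N\ge2q+n+2$.

**Step 1: fixing the mass in $B$.** Let $D=O(h^{-n})$ bound the number of eigenvalues of $P_h$ up to $E+2$. Apply Lemma 6 with $r=1$, $B_1=\chi$, $\gamma=h$ and $\delta=h^{N+2n+4}$. The exceptional set has measure $O(h^{N+1})$. So there is $x_h\in[0,h^N]$ such that $P'=P_h+x_h\chi$ has the following property. For unit vectors $u,v$ and $E'\le E+1$,
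$$\|(P'-E')u\|,\ \|(P'-E')v\|\le\delta\quad\Longrightarrow\quad|\langle\chi u,u\rangle-\langle\chi v,v\rangle|<h.\tag{6}$$

Apply Lemma 5 to $P'$. Take whichever of the real and imaginary parts of the quasimode has larger norm, and normalize it. This gives a real quasimode $(v,E_h)$ that is a Lagrangian state on $\Lambda\cup-\Lambda$. Its semiclassical measures are invariant, even in $\xi$, and supported on $\Lambda\cup-\Lambda$. Hence $v$ has measure $\delta_\Lambda^{\rm sym}$.

As a Lagrangian state, $v$ satisfies $\|v\|_{C^j}=O(h^{-n-j})$, and on $B$
$$v=\sum_{l=1}^qa_l(x;h)e^{iS_l(x)/h}+O_{C^\infty}(h^\infty),\tag{7}$$
with the $a_l$ bounded in $C^\infty$. Every subsequential limit of $a_l$ is nowhere zero, because its squared modulus is the density of $\delta^{\rm sym}_\Lambda$ on the $l$-th sheet. Put $z=(P'-E_h)v=O_{L^2}(h^\infty)$.

**Step 2: a potential near the nodal set.** Set
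$$\eta=h^{6n+2},\qquad R=v^2+\eta^2,\qquad F=|\nabla\arctan(v/\eta)|^2=\frac{\eta^2|\nabla v|^2}{R^2}.$$
Since $v^2\le R$, integration by parts gives
$$\int Fv^2\le\eta\int\nabla v\cdot\nabla\arctan(v/\eta)\le\frac{\pi\eta}2\|\Delta v\|_{L^1}\le C\eta h^{-2}=:\beta.$$
The $C^N$ norm of $F$ is bounded by a power of $1/h$. Put $\rho=h^{N+6n+5}$, and let $\varepsilon$ be a fixed power of $h$ so small that $\|\varepsilon F\|_{C^N}\le\rho$.

**Step 3: choosing the eigenvalue.** Put $\alpha=256D^2\beta$. We claim that for some $\tau\in[0,1]$, the operator $P'+\tau\varepsilon F$ has an eigenvalue $\lambda_h$ with $|\lambda_h-E_h|\le4\rho$, all of whose normalized eigenfunctions satisfy
$$\int F|u|^2\le\alpha.\tag{8}$$

We integrate eigenvalue speeds, as in [Ha, LZ]. Let $\lambda_j(\tau)$ and $u_j(\tau)$ be analytic eigenvalue branches and orthonormal eigenfunctions [Ka]. Then $\lambda_j'=\varepsilon\langle Fu_j,u_j\rangle\ge0$. Outside a countable set of $\tau$, branches that meet are identical, and the compression of $\varepsilon F$ to the eigenspace of $\lambda_j$ is $\lambda_j'$ times the identity.

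Call $j$ *active* at $\tau$ if $|\lambda_j(\tau)-E_h|\le4\rho$. At most $D$ branches are ever active. Since $\|(P'+\tau\varepsilon F-E_h)v\|\le2\rho$, (3) gives
$$\sum_{j\text{ active}}|\langle u_j,v\rangle|^2\ge\tfrac34.$$

If the claim fails, then for almost every $\tau$ all active branches have $\lambda_j'>\varepsilon\alpha$. For these branches $\|z\|^2\le\varepsilon^2\alpha\beta\le\varepsilon\beta\lambda_j'$. By Cauchy–Schwarz for the form $\langle F\cdot,\cdot\rangle$,
$$|\lambda_j-E_h|\,|\langle u_j,v\rangle|=|\tau\varepsilon\langle Fu_j,v\rangle+\langle u_j,z\rangle|\le2\sqrt{\varepsilon\beta\lambda_j'}.$$
Therefore
$$|\langle u_j,v\rangle|^2\le\lambda_j'\min\Big(\frac1{\varepsilon\alpha},\frac{4\varepsilon\beta}{(\lambda_j-E_h)^2}\Big).$$
Sum over active $j$ and integrate in $\tau$. Each branch is monotone, so
$$\frac34\le D\int_{\mathbb R}\min\Big(\frac1{\varepsilon\alpha},\frac{4\varepsilon\beta}{y^2}\Big)dy=8D\sqrt{\beta/\alpha}=\frac12.$$
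This contradiction proves the claim.

Set $W_h=x_h\chi+\tau\varepsilon F$, and let $u$ be any real normalized eigenfunction for $\lambda_h$. Then $z'=(P'-E_h)u$ satisfies $\|z'\|\le5\rho$. Elliptic estimates give $\|u\|_\infty=O(h^{-n})$.

**Step 4: the Wronskian is small.** Let $J=v\nabla u-u\nabla v$ and $f=uv/R$. Direct computation gives
$$h^2\,\mathrm{div}J=uz-vz',\qquad\nabla f=\frac JR+\frac{2\eta^2u\nabla v}{R^2}.$$
Since $|f|\le|u|/(2\eta)$ and $|fv|\le|u|$, we have $\int|f\,\mathrm{div}J|\le\eta$ for small $h$. Moreover
$$\frac{2\eta^2|u|\,|J|\,|\nabla v|}{R^2}\le\frac{|J|^2}{2R}+2Fu^2.$$
The identity $\int J\cdot\nabla f=-\int f\,\mathrm{div}J$ and (8) now give
$$\int\frac{|J|^2}R\le2\eta+4\alpha=O(\eta h^{-2n-2}).$$
As $R=O(h^{-2n})$, we conclude that
$$\|J\|_{L^2}=O(h^n).\tag{9}$$

**Step 5: localization over $B$.** Work in the coordinates on $B$. Let $Q(x,\xi)=\prod_l|\xi-dS_l(x)|^2$, and let $Q(x,hD)$ be the corresponding differential operator, with coefficients on the left. Let $B'\Subset B$ be a neighbourhood of $\mathrm{supp}\,\chi$, and put
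$$m(x)^2=1+h^{-n}\int_{|x'-x|<h}u(x')^2\,dx'.$$
We claim that
$$\sup_{B'}|Q(x,hD)u|/m\to0.\tag{10}$$

Take any sequence $h\to0$ and points $y_h\in B'$ converging to some $y_*$. On the unit ball define
$$\tilde u_h(y)=u(y_h+hy)/m(y_h),\qquad\tilde v_h(y)=v(y_h+hy).$$
The $\tilde u_h$ are bounded in $L^2$ and solve uniformly elliptic equations with coefficients bounded in $C^N$. So a subsequence converges in $C^{2q}_{\rm loc}$ to some $\tilde u$. The limit solves a constant-coefficient elliptic equation, hence is analytic.

By (7), along a further subsequence $\tilde v_h$ converges smoothly to
$$\tilde v(y)=\sum_lc_le^{i\,dS_l(y_*)\cdot y},\qquad c_l\ne0.$$
The frequencies are distinct, so $\tilde v\not\equiv0$. Also $Q(y_*,D)\tilde v=0$.

By (9), $\tilde v_h\nabla\tilde u_h-\tilde u_h\nabla\tilde v_h$ is $O(h^{1+n/2})$ in $L^2$. Hence $\tilde v\nabla\tilde u=\tilde u\nabla\tilde v$. Thus $\tilde u/\tilde v$ is constant on an open set, and by analyticity $\tilde u$ is a constant multiple of $\tilde v$. It follows that
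$$\frac{(Q(x,hD)u)(y_h)}{m(y_h)}\to(Q(y_*,D)\tilde u)(0)=0.$$
This proves (10). Since $\int_{B'}m^2=O(1)$, we get $\|Q(x,hD)u\|_{L^2(B')}\to0$. So every semiclassical measure $\nu$ of $u$ is supported, over $B'$, in $\{Q=0\}\subset\Lambda\cup-\Lambda$.

**Step 6: conclusion.** The measure $\nu$ is invariant, and it is even because $u$ is real. Its restriction to $\Lambda\cup-\Lambda$ is therefore $c\,\delta_\Lambda^{\rm sym}$ for some $c\in[0,1]$. Step 5 gives $\int\chi\,d\nu=c\int\chi\,d\delta_\Lambda^{\rm sym}$.

On the other hand $\|z\|,\|z'\|\le\delta$, so (6) gives $\int\chi\,d\nu=\int\chi\,d\delta^{\rm sym}_\Lambda>0$. Hence $c=1$. ∎

**Lemma 9.** *Let $V=0$ and $E=1$. For every $N'$ there are smooth metrics $g_h=e^{2f_h}g$, with $\|f_h\|_{C^{N'}}\to0$, and eigenvalues $\lambda_h\to1$ of $-h^2\Delta_{g_h}$, for which the conclusion of Proposition 8 holds.*

*Proof.* Take an integer $N>N'+n/2+1$, and let $W_h,\lambda_h$ be given by Proposition 8. Put $a=(n-2)/2$. The conformal change formula shows that $e^{-af}u$ is a $\lambda_h$-eigenfunction of $-h^2\Delta_{e^{2f}g}$ exactly when
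$$-h^2\Delta_gu+\big[h^2(a\Delta_g f+a^2|\nabla f|^2)-\lambda_h(e^{2f}-1)\big]u=\lambda_hu.$$
The bracket equals $W_h$ if
$$f=(2\lambda_h-ah^2\Delta_g)^{-1}\big[-W_h+a^2h^2|\nabla f|^2-\lambda_h(e^{2f}-1-2f)\big].$$

The inverse is bounded on $H^N$, and $ah^2$ times the inverse is bounded from $H^{N-1}$ to $H^N$, both uniformly in $h$. Both spaces are algebras. So the right side is a contraction on a small ball of $H^N$, and its fixed point satisfies $\|f_h\|_{H^N}=O(h^N)$. The function $f_h$ is smooth: by elliptic regularity if $a>0$, and because $e^{2f_h}=1-W_h/\lambda_h$ if $a=0$.

As half-densities, the new eigenfunctions are $e^{f_h}$ times the old ones, and $e^{f_h}\to1$ uniformly. ∎

**Proof of Theorem 3.** Let $\mathcal X$ be the space of potentials, a conformal class, or the space of all metrics, with the $C^\infty$ topology. Each is a Baire space. Fix real $a_1,a_2,\dots\in C_c^\infty(T^*M)$, dense in $C_0(T^*M;\mathbb R)$.

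For $j\in\mathbb N$ and $c=(c_0,\dots,c_j)\in\mathbb Q^{j+1}$, define $\mathcal G_{j,c}\subset\mathcal X$ by the following condition. For some $h<1/j$, the operator has an eigenvalue $\lambda$ with $|\lambda-c_0|<1/j$, all of whose real normalized eigenfunctions satisfy
$$|\langle\mathrm{Op}_h(a_i)u,u\rangle-c_i|<1/j\qquad(1\le i\le j).$$
This set is open, by continuity of spectral projectors at fixed $h$ and compactness of the unit sphere of an eigenspace. Its boundary is therefore closed and nowhere dense. So
$$\mathcal R=\mathcal X\setminus\bigcup_{j,c}\partial\mathcal G_{j,c}$$
is residual.

Suppose a point of $\mathcal R$ has a Diophantine torus $\Lambda$ of energy $E$. Given $j$, choose $c$ with $|c_0-E|<1/(2j)$ and $|c_i-\int a_i\,d\delta_\Lambda^{\rm sym}|<1/(2j)$. Proposition 8, or Lemma 9 for metrics, applies with arbitrarily many derivatives. It shows that the point lies in the closure of $\mathcal G_{j,c}$. The point is not on the boundary, so it lies in $\mathcal G_{j,c}$.

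Letting $j\to\infty$ gives eigenfunctions with $h_j\to0$, eigenvalues tending to $E$, and semiclassical measure $\delta_\Lambda^{\rm sym}$. ∎

## 6. Proof of Theorem 4

We sharpen the counting argument of [GH]. We use the following facts from [GH, §2 and Proposition 3.2], in the numbering of the arXiv version. For each integer $\gamma\ge4$, the truncated quantum normal form $K(I,t;h)$ has these properties for $0<t<t_0$ and small $h$.

* Its $t$-derivatives are uniformly bounded.
* The map $I\mapsto(K,\partial_tK)$ is uniformly bi-Lipschitz on $\mathcal D$.
* For points $I_m$ of a translate of $h\mathbb Z^2$ within $\sqrt2h$ of $\mathcal E(t)$, there are unit vectors $v_m$ with $\|(P_h(t)-\mu_m)v_m\|=O(h^{\gamma+1})$, where $\mu_m=K(I_m,t;h)$.
* If $I_m\to I$, then $v_m$ concentrates on $\Lambda_I$ and $\mu_m$ tends to its energy.

The number $t_0$ can be taken independent of $\gamma$, since changing the truncation alters $K$ and its derivatives by $O(h)$.

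Let $h=2^{-j}$. For distinct $I_m,I_{m'}\in\mathcal D$, the function $f(t)=K(I_m,t;h)-K(I_{m'},t;h)$ satisfies $|f|+|f'|\ge ch$ and $|f''|\le C$. Divide $(0,t_0)$ into $O(1/h)$ intervals of length at most $c'h$, with $c'$ small. If $|f|\le2h^\gamma$ somewhere in one of them, then $|f'|\ge ch/4$ throughout it. So $\{|f|\le2h^\gamma\}$ meets it in an interval of length $O(h^{\gamma-1})$.

There are $O(h^{-4})$ pairs $(m,m')$. Hence the windows $[\mu_m-h^\gamma,\mu_m+h^\gamma]$ are pairwise disjoint unless $t$ lies in one of $O(h^{-5})$ intervals of length $O(h^{\gamma-1})$. The set $Z_\gamma$ of $t$ that are exceptional for infinitely many $j$ has Hausdorff dimension at most $5/(\gamma-1)$. Thus $Z=\bigcap_\gamma Z_\gamma$ has dimension zero.

Let $t\notin Z$, and fix $\gamma$ with $t\notin Z_\gamma$. For $I\in\mathcal E(t)$, let $\mathcal N_j(I)$ be the number of eigenvalues in the window of the lattice point nearest to $I$, breaking ties in a fixed way. For large $j$ the windows are disjoint, and $\mathcal N_j\ge1$ by (3). Each lattice cell has area $h^2$, so Weyl's law gives
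$$\limsup_j\int_{\mathcal E(t)}\mathcal N_j\,dI\le(2\pi)^{-2}\,\mathrm{vol}\{E_-\le p_t\le E_+\}.$$
By Fatou's lemma, $\mathcal N=\liminf_j\mathcal N_j$ satisfies the stated integral bound.

Suppose $\mathcal N(I)<\infty$, and pass to a subsequence with $\mathcal N_j(I)=\mathcal N(I)$. By (3), some normalized eigenfunction $u$ in the window has $|\langle u,v_m\rangle|^2\ge1/\mathcal N(I)-o(1)$. Pass to a further subsequence along which $u$ has a semiclassical measure $\nu$.

For any real $\chi\in C_c^\infty(T^*M)$ equal to $1$ near $\Lambda_I$, we have $\mathrm{Op}_h(\chi)v_m=v_m+o(1)$. Therefore
$$\int\chi^2d\nu=\lim\|\mathrm{Op}_h(\chi)u\|^2\ge\liminf|\langle u,\mathrm{Op}_h(\chi)v_m\rangle|^2\ge\frac1{\mathcal N(I)}.$$
Letting $\chi$ decrease to the indicator of $\Lambda_I$ gives $\nu(\Lambda_I)\ge1/\mathcal N(I)$. ∎
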